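# Decay and modified scattering for the Cauchy problem of the Maxwell–Schrödinger system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of solutions of the Maxwell–Schrödinger system in $\mathbb R^{1+3}$ with regular, localized initial data, when the wave function is small and the electromagnetic field is arbitrarily large. Both decay at the linear rates. The wave function scatters after an explicit logarithmic phase correction. The field scatters to a free wave whose infrared singularity is Weinberg's soft factor. More generally, the set of data with this behaviour is open and contains data of arbitrarily large charge. The matter is allowed to move at the speed of light, where it resonates with the field.

## 1. Introduction

In the Coulomb gauge the Maxwell–Schrödinger system is

$$
i\partial_tu=-\tfrac12D^2u+\phi u,\qquad \Box A=\mathbb PJ,\qquad \operatorname{div}A=0. \tag{1.1}
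$$

Here $D=\nabla-iA$, $\phi=(-\Delta)^{-1}|u|^2$, $J=\operatorname{Im}(\bar u\,Du)$, $\Box=\partial_t^2-\Delta$, and $\mathbb P$ is the projection onto divergence-free fields. The electric and magnetic fields are $E=-\partial_tA-\nabla\phi$ and $B=\operatorname{curl}A$. Other normalizations of the mass are equivalent by scaling. The charge $\|u\|_2^2$ is conserved.

### 1.1. Previous results

Global existence is well understood. Guo, Nakamitsu and Strauss [GNS] constructed weak solutions. Nakamura and Wada [NW] obtained global strong solutions. Bejenaru and Tataru [BT] proved global well-posedness in the energy space. These theorems give no decay.

The known results on long-time behaviour concern the *final state* problem, in which one prescribes asymptotic data and solves backwards from $t=\infty$.

- Tsutsumi [T] and Shimomura [Sh] treated small asymptotic data.
- Ginibre and Velo treated large Maxwell data [GV1]. They then treated data of any size whose velocity distribution vanishes near the speed of light [GV2, GV3].
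- Liu and Wada [LW] treated large asymptotic data in the Lorenz gauge.

These constructions do not say which *initial* data disperse. To my knowledge, neither decay nor scattering was known for the Cauchy problem, even for small Schwartz data. The exception is the case where (1.1) reduces to the Hartree equation, for which see Hayashi and Naumkin [HN].

The corresponding problem has been solved for relativistic matter: for Maxwell–Dirac with small data [FST, HIS, CL], and, with a large Maxwell field, for massive Maxwell–Klein–Gordon [FWY] and Vlasov–Maxwell [Bi]. In those models matter moves more slowly than light. A Schrödinger wave contains all velocities, so part of it travels with the radiation forever.

### 1.2. Results

We prescribe $(u,A,\partial_tA)=(u_0,A_0,A_1)$ at time $t=1$. Fix a sufficiently large even integer $N$ and put $\delta=1/(4N)$. Define

$$
\|(A_0,A_1)\|_{\mathcal M}=\sum_{j=0,1}\Big(\|A_j\|_{H^{N-j}}+\|\langle x\rangle A_j\|_2+\|\langle x\rangle^2\nabla A_j\|_{H^{3-j}}\Big).
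$$

Let $X$ be the space of data with $A_0,A_1$ real and divergence free, normed by

$$
\|u_0\|_{H^N}+\|\langle x\rangle^Nu_0\|_2+\|(A_0,A_1)\|_{\mathcal M}.
$$

We use one result about (1.1), namely [NW, Theorems 1.1 and 1.2]. It states that data in $H^N\times H^N\times H^{N-1}$ satisfying the gauge condition generate a unique global solution, continuous in time in that space. The solution depends continuously on the data on each bounded time interval.

Define

$$
\mathcal N(t)=t^{3/2}\|u(t)\|_\infty+\|u(t)\|_{H^N},\qquad
\mathcal O=\Big\{\text{data in }X:\ \sup_{t\ge1}t^{-\delta}\mathcal N(t)<\infty\Big\}.
$$

**Theorem 1 (data that disperse).**

(a) For every $M$ there is $\varepsilon>0$ such that all data with $X$-norm at most $M$ and $\|u_0\|_{H^N}\le\varepsilon$ belong to $\mathcal O$.

(b) The set $\mathcal O$ is open in $X$.

(c) For every Schwartz function $g$ and all sufficiently large $\tau$, the datum $\big(\tau^{-3/2}e^{i|x|^2/2\tau}g(x/\tau),0,0\big)$ belongs to $\mathcal O$.

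To describe the asymptotics, let $K(t)=|\nabla|^{-1}\sin(t|\nabla|)$. To a velocity density $\rho(v)$ we associate a freely streaming current, its retarded potential, and a phase:

$$
\begin{gathered}
J_\infty(t,x)=\frac{x}{t^4}\,\rho\Big(\frac xt\Big),\qquad A_\infty(t)=\int_0^tK(t-s)\,\mathbb PJ_\infty(s)\,ds,\\
\Phi(v)=(-\Delta)^{-1}\rho\,(v)-v\cdot A_\infty(1,v).
\end{gathered}\tag{1.2}
$$

**Theorem 2 (asymptotics).** Every solution with data in $\mathcal O$ has the following properties for $t\ge1$.

(i) *Linear decay rates.*

$$
\|u\|_\infty\lesssim t^{-3/2},\qquad \|E\|_\infty+\|B\|_\infty\lesssim t^{-1},\qquad \|u\|_{H^N}+\|\nabla_{t,x}A\|_{H^{N-1}}\lesssim1 .
$$

(ii) *Modified scattering.* There is a continuous $W\in L^2\cap L^\infty$ with $\langle v\rangle^3|W|^2\in L^2$ such that

$$
\Big\|\,t^{3/2}e^{-it|v|^2/2}u(t,tv)-e^{-i\Phi(v)\log t}\,W(v)\Big\|_{L^2_v\cap L^\infty_v}\lesssim t^{-\gamma},\qquad \gamma=\tfrac1{1600}.
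$$

Here $\Phi$ is given by (1.2) with $\rho=|W|^2$. It is bounded and continuous.

(iii) *The correction is necessary.* In the sense of distributions,

$$
\big((v\cdot\nabla)^2+v\cdot\nabla-\Delta\big)\Phi=(1-|v|^2)|W|^2. \tag{1.3}
$$

If $u\not\equiv0$, then $u$ is not asymptotic in $L^2$ to any free Schrödinger wave.

(iv) *Radiation.* There is a free wave $A_+$ with $\|\nabla_{t,x}(A-A_+)\|_{H^{N-1}}\lesssim t^{-1/2}$. Its amplitude $\alpha_+(\xi)=e^{it|\xi|}(\partial_t-i|\xi|)\widehat{A_+}(t,\xi)$ satisfies

$$
\frac1{|\xi|}\Big(\alpha_+(\xi)-\frac{\mathfrak s(\xi/|\xi|)}{|\xi|}\Big)\in L^2,\qquad
\mathfrak s(\omega)=\lim_{\epsilon\downarrow0}\ i\!\int\frac{v-(v\cdot\omega)\omega}{1-v\cdot\omega+i\epsilon}\,|W(v)|^2\,dv,
$$

where the limit exists in $L^2(\mathbb S^2)$.

The function $\mathfrak s$ is Weinberg's soft factor [We], including its Cherenkov pole at $v\cdot\omega=1$. If $\mathfrak s\ne0$, then the photon number $\int|\alpha_+|^2|\xi|^{-1}d\xi$ is infinite. In that case the data of $A_+$ are not in $L^2\times\dot H^{-1}$, a condition assumed in [GV3, (A4)]. Section 5 shows that this case occurs.

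We do not prove that $\mathcal O=X$, and we have not optimized $N$ or $\gamma$.

### 1.3. Method

Several ingredients come from earlier work. The variable $v=x/t$, the wave equation for $x\cdot A$, the use of scaling derivatives, and a phase built from a frequency-truncated potential all appear in Ginibre–Velo [GV2, GV3]. Pairing a slowly growing weighted norm with a bounded $L^\infty$ norm follows [HN]. The covariant energies follow [NW]. The oscillating data in Theorem 1(c) go back to Cazenave and Weissler [CW].

The difficulty in the forward problem is that radiation makes the effective potential rough near $|v|=1$. We address it in three ways.

1. We move the high-frequency radiation emitted before time $\sqrt t$ into the operator that defines the second-order energy. This bounds the $H^2$ norm of the profile by about $t^{1/4}$.
2. That growth is just too large for the usual argument giving $L^\infty$ decay. We recover the missing gain from an $L^4$ bound on the gradient of the potential, which yields a uniform Hölder bound for the phase-corrected profile.
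3. No step uses smallness. This gives both large fields and openness.

## 2. Preliminaries

### 2.1. Notation and standard inequalities

We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. The operator $P_{\le\lambda}$ is a smooth, real, radial cutoff to frequencies $|\xi|\lesssim\lambda$. We set $P_{>\lambda}=1-P_{\le\lambda}$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$.

An exponent $p+$ means $p+c\delta$, where $c>0$ is an absolute constant, **independent of $N$**. Only finitely many such constants occur, and $N$ is chosen so large that every $c\delta$ is less than $10^{-4}$. Implicit multiplicative constants may depend on $N$.

Hardy's inequality in Fourier space gives

$$
\||\nabla|^{-1}f\|_2+\||x|\mathbb Pf\|_2\lesssim\||x|f\|_2. \tag{2.1}
$$

We use the Gagliardo–Nirenberg inequalities

$$
\|\partial^\alpha f\|_{2/\vartheta}\lesssim\|f\|_\infty^{1-\vartheta}\|f\|_{H^m}^{\vartheta}\quad\Big(\tfrac{|\alpha|}m\le\vartheta\le1\Big),\qquad
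\|\nabla f\|_4^2\lesssim\|f\|_\infty\|\Delta f\|_2, \tag{2.2}
$$

and the dispersive estimates for the wave equation

$$
\|e^{it|\nabla|}P_\lambda f\|_\infty\lesssim\frac{\lambda^3}{1+\lambda|t|}\|P_\lambda f\|_1,\qquad
\big\||\nabla|^{-1}e^{it|\nabla|}f\big\|_4\lesssim|t|^{-1/2}\|f\|_{4/3}. \tag{2.3}
$$

The second estimate in (2.3) follows from the first by interpolation with $L^2$ and the Littlewood–Paley inequality.

### 2.2. Self-similar variables

Put $\psi=x\cdot A$ and define $w,a,\varphi,b$ by

$$
u(t,x)=t^{-3/2}e^{i|x|^2/2t}w(t,x/t),\qquad a(t,v)=tA(t,tv),
$$

$$
\varphi(t,v)=t\phi(t,tv)=(-\Delta)^{-1}|w|^2,\qquad b(t,v)=\varphi(t,v)-\psi(t,tv).
$$

Write $\nabla_a=\nabla-ia$ and $\Delta_a=\nabla_a^2$. Under $u\mapsto w$, the operator $D$ becomes $iv+t^{-1}\nabla_a$. The Schrödinger equation and the current become

$$
i\partial_tw+\frac1{2t^2}\Delta_aw=\frac bt\,w,\qquad t^3J(t,tv)=v|w|^2+\frac1t\operatorname{Im}(\bar w\nabla_aw). \tag{2.4}
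$$

Let $S=t\partial_t+x\cdot\nabla$. For a vector field $V$, set $\Gamma V=\big(V,\,SV,\,\nabla(x\cdot V)\big)$. Since $\partial_ta=(A+SA)(t,tv)$, we have for $p=2,4$

$$
\|a\|_p+\|t\partial_ta\|_p+\|\nabla b\|_p\lesssim t^{1-3/p}\|\Gamma A\|_p+\|\nabla\varphi\|_p. \tag{2.5}
$$

### 2.3. Free waves

For $s>0$ let

$$
[G]_s=\|(s+|x|)G\|_2+\|(s+|x|)^2\nabla G\|_2 .
$$

**Lemma 3.** Let $U(t)$ be $K(t)$ or $|\nabla|^{-1}\cos(t|\nabla|)$. Suppose $\operatorname{div}G=0$, and let $V(t)=U(t-s)G$ for $t>s$. Then $x\cdot V=U(t-s)(x\cdot G)$, and:

(a) $\|\Gamma V\|_2\lesssim\|(s+|x|)G\|_2$.

(b) $\|\nabla\Gamma V\|_2\lesssim s^{-1}[G]_s$.

(c) $\|\Gamma V\|_4\lesssim(t-s)^{-1/2}s^{-1/4}[G]_s$.

(d) If $0<\mu\le1/s$ and $Z=P_{>\mu}(x\cdot V)$, then $\|Z\|_2+\|SZ\|_2\lesssim\mu^{-1}[G]_s$.

*Proof.* The symbol of $U$ is radial and $\xi\cdot\hat G=0$. Taking the divergence in $\xi$ therefore gives the formula for $x\cdot V$. No mass appears at $\xi=0$, because $\hat V\in L^2$ by (2.1).

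The symbol is $|\xi|^{-1}$ times a function of $t|\xi|$, so

$$
SV=sU'(t-s)G+U(t-s)(G+x\cdot\nabla G).
$$

Hence each component of $\Gamma V$ is a linear combination of terms $|\nabla|^{-1}e^{\pm i(t-s)|\nabla|}g$, where $g$ is one of

$$
G,\qquad x\cdot\nabla G=\partial_k(x_kG)-3G,\qquad s|\nabla|G,\qquad \nabla(x\cdot G).
$$

For each of these,

$$
\||\nabla|^{-1}g\|_2\lesssim\|(s+|x|)G\|_2,\qquad \|g\|_2\lesssim s^{-1}[G]_s,\qquad \|g\|_{4/3}\lesssim s^{-1/4}[G]_s .
$$

The first bound uses (2.1). The last uses $\|(s+|x|)^{-1}\|_4\approx s^{-1/4}$ and the boundedness of the Riesz transforms. With (2.3), this proves (a)–(c).

The $L^2$ bounds for $V$ and $SV$ did not use $\operatorname{div}G=0$. We may thus apply them with $G$ replaced by $P_{>\mu}f$, where $f=x\cdot G$. By Plancherel's theorem,

$$
\|(s+|x|)P_{>\mu}f\|_2\lesssim\mu^{-1}\big(\|\hat f\|_2+\||\xi|\nabla\hat f\|_2\big)\lesssim\mu^{-1}\big(\|f\|_2+\||x|\nabla f\|_2\big)\lesssim\mu^{-1}[G]_s .
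$$

This proves (d). ∎

## 3. The a priori estimate

**Proposition 4.** Let $R\ge1$ and $1\le\tau\le T_*<\infty$. Let $(u,A)$ solve (1.1), with $(u,A,\partial_tA)$ continuous in $H^N\times H^N\times H^{N-1}$. Assume:

- **(H1)** At time $\tau$, $A$ has the same Cauchy data as a divergence-free free wave $A^{\rm lin}$, whose data $(A_0,A_1)$ at time $1$ satisfy $\|(A_0,A_1)\|_{\mathcal M}\le R$.
- **(H2)** $\|w(\tau)\|_{H^2}+\|\langle v\rangle^Nw(\tau)\|_2\le R$.
- **(H3)** $\mathcal N(t)\le Rt^\delta$ on $[\tau,T_*]$.

Then there is a constant $C_R$, independent of $\tau$ and $T_*$, such that on $[\tau,T_*]$

$$
\mathcal N(t)\le C_R,\qquad \|u(t)\|_{H^N}\le C_Re^{C_R(t-\tau)}\|u(\tau)\|_{H^N}. \tag{3.1}
$$

The proof occupies this section. All constants may depend on $R$, but not on $\tau$ or $T_*$. With $F=\mathbb PJ$,

$$
A(t)=A^{\rm lin}(t)+\int_\tau^tK(t-s)F(s)\,ds. \tag{3.2}
$$

Since $K(0)=0$, the operator $\Gamma$ passes under the integral.

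The wave $A^{\rm lin}$ is the sum of two waves as in Lemma 3, with $s=1$ and $G=A_1$ or $G=|\nabla|A_0$. Plancherel's theorem and the Leibniz rule give

$$
[|\nabla|A_0]_1\lesssim\|A_0\|_2+\|\langle x\rangle^2\nabla A_0\|_{H^1}.
$$

So $[G]_1\lesssim1$ in both cases. Using Sobolev embedding for $t\le2$, we obtain

$$
\|\Gamma A^{\rm lin}\|_{H^1}\lesssim1,\qquad \|\Gamma A^{\rm lin}\|_4\lesssim t^{-1/2}. \tag{3.3}
$$

Charge conservation and (H3) give

$$
\|w\|_2\lesssim1,\qquad \|w\|_\infty\lesssim t^{0+},\qquad \|\nabla\varphi\|_p\lesssim\big\||w|^2\big\|_{L^1\cap L^\infty}\lesssim t^{0+}\quad(2\le p\le\infty). \tag{3.4}
$$

### Step 1. Field energy and localization

By (2.2) and $\|A\|_\infty\lesssim\|\nabla A\|_{H^1}$,

$$
\|J\|_{H^{N-1}}\lesssim\|u\|_\infty\|u\|_{H^N}\big(1+\|\nabla A\|_{H^{N-1}}\big). \tag{3.5}
$$

The coefficient $\|u\|_\infty\|u\|_{H^N}\lesssim t^{-3/2+}$ is integrable. The wave energy inequality and Gronwall's lemma yield

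$$
\|\nabla_{t,x}A\|_{H^{N-1}}+\|A\|_{W^{N-2,\infty}}\lesssim1. \tag{3.6}
$$

Next let $m=\min(\langle x\rangle,n)$ with $n\ge1$, and put

$$
c_k=\sum_{|\alpha|\le k}\|m^{N-k}\partial^\alpha u\|_2.
$$

Since $m\ge1$ and $|\nabla m|\le1$, one integration by parts gives $c_k^2\lesssim c_{k-1}c_{k+1}$ for $1\le k<N$. Hence $c_k\lesssim c_0^{1-k/N}c_N^{k/N}$.

From $\partial_t|u|^2+\operatorname{div}J=0$ and (3.6) we get $\frac d{dt}c_0^2\lesssim c_0c_1$. Therefore

$$
\frac d{dt}c_0^{1/N}\lesssim c_N^{1/N}\lesssim t^{\delta/N}.
$$

By (H2), $c_0(\tau)\lesssim\tau^N$. Integrating and letting $n\to\infty$ gives

$$
\|\langle x/t\rangle^Nu\|_2\lesssim t^\delta .
$$

The bounds on $c_k$ and the equation also show that $w$ is $C^1$ in time with values in $H^4$. This justifies the computations with $w$ below.

Interpolation between $L^\infty$ and $W^{N-2,\infty}$ gives $\|u\|_{W^{1,\infty}}\lesssim t^{-3/2+}$. On the unit ball $Q$ centred at $x$ we also have

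$$
\|u\|_{W^{1,\infty}(Q)}\lesssim\|u\|_{L^2(Q)}^{1/2}\|u\|_{H^6(Q)}^{1/2}\lesssim t^\delta\langle x/t\rangle^{-N/2}.
$$

Take the geometric mean of these two bounds with weights $1-6/N$ and $6/N$. With (3.6), this gives

$$
|u|+|Du|\lesssim t^{-3/2+}\langle x/t\rangle^{-3},\qquad |w|\lesssim t^{0+}\langle v\rangle^{-3}. \tag{3.7}
$$

### Step 2. One derivative of the profile

By (2.1) and (3.7),

$$
\|(t+|x|)F\|_2\lesssim\|u\|_2\,\|(t+|x|)Du\|_\infty\lesssim t^{-1/2+}. \tag{3.8}
$$

Lemma 3(a) and (3.2) give $\|\Gamma A\|_2\lesssim t^{1/2+}$. By (2.5),

$$
\|a\|_2+\|t\partial_ta\|_2+\|\nabla b\|_2\lesssim t^{0+}. \tag{3.9}
$$

The formula for $x\cdot V$ in Lemma 3 also shows that $b\in\dot H^1\subset L^6$.

Equation (2.4) gives the identity

$$
\frac12\frac d{dt}\|\nabla_aw\|_2^2=-\frac1t\int(t\partial_ta+\nabla b)\cdot\operatorname{Im}(\bar w\nabla_aw)\,dv .
$$

The right side is at most $Ct^{-1+}\|\nabla_aw\|_2$, by (3.4) and (3.9). At time $\tau$ we have $\|\nabla_aw\|_2\lesssim\tau^{0+}$. Thus

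$$
\|\nabla_aw\|_2\lesssim t^{0+}. \tag{3.10}
$$

### Step 3. The potentials in $L^4$

Write $Du=i(x/t)u+t^{-1}\ell$. Then $\|\ell\|_2=\|\nabla_aw\|_2$. We have

$$
\operatorname{curl}F=\operatorname{curl}J=\operatorname{Im}(\overline{Du}\times Du)-B|u|^2 .
$$

Because $x\times x=0$, it follows that

$$
|\operatorname{curl}F|\lesssim t^{-1}|\ell|\big(|Du|+|x/t||u|\big)+|B||u|^2 .
$$

By (3.6), (3.7) and (3.10), $\|(t+|x|)^2\operatorname{curl}F\|_2\lesssim t^{-1/2+}$.

Apply the identity $\|\nabla G\|_2^2=\|\operatorname{curl}G\|_2^2+\|\operatorname{div}G\|_2^2$ to $G=\min(t+|x|,n)^2F$. Use $\operatorname{div}F=0$ and (3.8), and let $n\to\infty$. This gives

$$
[F(t)]_t\lesssim t^{-1/2+}. \tag{3.11}
$$

Lemma 3(c) and (3.3) now yield

$$
\|\Gamma A\|_4\lesssim t^{-1/2}+\int_\tau^t(t-s)^{-1/2}s^{-3/4+}\,ds\lesssim t^{-1/4+}. \tag{3.12}
$$

By (2.5),

$$
\|a\|_4+\|t\partial_ta\|_4+\|\nabla b\|_4\lesssim t^{0+}. \tag{3.13}
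$$

### Step 4. Two derivatives of the profile

We claim that

$$
\|\Delta_aw\|_2+\|w\|_{H^2}\lesssim t^{1/4+},\qquad \|\nabla w\|_4\lesssim t^{1/8+}. \tag{3.14}
$$

Let $Y(t)=\sup_{\tau\le s\le t}\|\Delta_aw(s)\|_2$. Since $\operatorname{div}a=0$,

$$
\|(\Delta_a-\Delta)w\|_2\le2\|a\|_4\|\nabla w\|_4+\|a\|_4^2\|w\|_\infty .
$$

In particular $Y(\tau)\lesssim\tau^{0+}$. With (2.2) and Young's inequality, the same bound gives

$$
\|\Delta w\|_2\lesssim Y+t^{0+},\qquad \|\nabla w\|_4+\|\nabla_aw\|_4\lesssim t^{0+}(1+Y)^{1/2}. \tag{3.15}
$$

It therefore suffices to prove $Y\lesssim t^{1/4+}$.

*Splitting the radiation.* Fix $T\in[\tau,T_*]$ and work on $I=[T,\min(2T,T_*)]$. Set $\mu=T^{-1/2}$ and $T'=\max(\tau,\sqrt T)$. Define

$$
\psi^{\rm early}=x\cdot A^{\rm lin}+\int_\tau^{T'}x\cdot K(t-s)F(s)\,ds,\qquad \psi^\sharp=P_{>\mu}\psi^{\rm early},
$$

$$
\psi^\flat=\psi-\psi^\sharp=P_{\le\mu}\psi^{\rm early}+\int_{T'}^tx\cdot K(t-s)F(s)\,ds .
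$$

The first integral is either empty or involves only times $s\le1/\mu$. By (3.11),

$$
1+\int_\tau^{T'}[F(s)]_s\,ds\lesssim T^{1/4+}.
$$

Lemma 3(d) therefore gives

$$
\|\psi^\sharp\|_2+\|S\psi^\sharp\|_2\lesssim T^{3/4+}.
$$

Lemma 3(a) and (b) give

$$
\|\Delta\psi^\flat\|_2\lesssim\mu T^{1/4+}+\int_{\sqrt T}^\infty s^{-3/2+}\,ds\lesssim T^{-1/4+}.
$$

Estimating each term as in (3.12), we also have $\|\nabla\psi^\flat\|_4\lesssim T^{-1/4+}$.

Now set $q(t,v)=-t\psi^\sharp(t,tv)$ and $b^\flat(t,v)=\varphi(t,v)-\psi^\flat(t,tv)$. Then $b=b^\flat+q/t$. Rescaling and using $-\Delta\varphi=|w|^2$, we find on $I$

$$
\|q\|_2+\|t\partial_tq\|_2+\|\Delta b^\flat\|_2\lesssim T^{1/4+},\qquad \|\nabla b^\flat\|_4\lesssim T^{0+}. \tag{3.16}
$$

*The modified energy.* Let $H=-\frac12\Delta_a+q$ and $h=Hw$. Lemma 3(b) shows that $q\in H^2$, so $h\in H^2$. Equation (2.4) reads $i\partial_tw=(t^{-2}H+t^{-1}b^\flat)w$. Moreover,

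$$
\partial_tH=i\,\partial_ta\cdot\nabla_a+\partial_tq,\qquad [H,b^\flat]=-\nabla b^\flat\cdot\nabla_a-\tfrac12\Delta b^\flat .
$$

Consequently,

$$
\big(i\partial_t-t^{-2}H-t^{-1}b^\flat\big)h=-\frac1t\,(t\partial_ta+\nabla b^\flat)\cdot\nabla_aw+\Big(i\partial_tq-\frac{\Delta b^\flat}{2t}\Big)w .
$$

By (3.4), (3.13), (3.15) and (3.16), the right side has $L^2$ norm at most

$$
CT^{-1+}Y(t)^{1/2}+CT^{-3/4+}.
$$

The operator $t^{-2}H+t^{-1}b^\flat$ is symmetric, and $\|h+\frac12\Delta_aw\|_2=\|qw\|_2\lesssim T^{1/4+}$. The $L^2$ energy inequality for $h$ thus gives, for $t\in I$,

$$
\|\Delta_aw(t)\|_2\le\|\Delta_aw(T)\|_2+CT^{1/4+}+CT^{0+}Y(t)^{1/2}.
$$

Summing over $T=2^k\tau\le t$ yields $Y(t)\lesssim t^{1/4+}+t^{0+}Y(t)^{1/2}$. This proves (3.14).

By (2.4), $\partial_t|w|^2=-t^{-2}\operatorname{Im}(\bar w\Delta_aw)$. So (3.7) and (3.14) also give

$$
\big\|\langle v\rangle^3\partial_t|w|^2\big\|_2\lesssim t^{-7/4+}. \tag{3.17}
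$$

### Step 5. Sharp decay of the wave function

Define

$$
\theta(t)=\int_\tau^tP_{\le s^{1/8}}b(s)\,\frac{ds}s,\qquad z=e^{i\theta}w,\qquad \tilde a=a+\nabla\theta .
$$

By (3.9), (3.13) and (3.14),

$$
\|\tilde a\|_4\lesssim t^{0+},\qquad \|\Delta\theta\|_2+\|\nabla z\|_4\lesssim t^{1/8+}.
$$

We have $\Delta_{\tilde a}z=e^{i\theta}\Delta_aw$ and

$$
(\Delta-\Delta_{\tilde a})z=2i\tilde a\cdot\nabla z+i(\Delta\theta)z+|\tilde a|^2z .
$$

Hence

$$
\|(\Delta-\Delta_{\tilde a})z\|_2\lesssim t^{1/8+},\qquad \|\Delta z\|_2\lesssim t^{1/4+}. \tag{3.18}
$$

The equation for $z$ is

$$
i\partial_tz+\frac1{2t^2}\Delta z=r,\qquad r=\frac1t\big(P_{>t^{1/8}}b\big)z+\frac1{2t^2}(\Delta-\Delta_{\tilde a})z. \tag{3.19}
$$

Bernstein's inequality gives $\|P_{>\lambda}b\|_\infty\lesssim\lambda^{-1/4}\|\nabla b\|_4$ and $\|P_{>\lambda}b\|_2\lesssim\lambda^{-1}\|\nabla b\|_2$. Put $\kappa=1/200$. Then $\|r\|_2\lesssim t^{-9/8+}$, and

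$$
\|P_{\le\lambda}r(t)\|_\infty\lesssim t^{-33/32+}+\lambda^{3/2}t^{-15/8+}\lesssim t^{-41/40}\qquad\text{if }\lambda\le t^{1/2+\kappa}. \tag{3.20}
$$

We claim that, uniformly in $t$ and in dyadic $\lambda\ge1$,

$$
\|P_\lambda z(t)\|_\infty\lesssim\lambda^{-\kappa/2}. \tag{3.21}
$$

Define $t_\lambda$ by $\lambda=t_\lambda^{1/2+\kappa}$, and let $t'=\max(\tau,t_\lambda)$. For $\tau\le t\le t'$ and any real $\sigma$,

$$
\|e^{i\sigma\Delta}P_\lambda z(t)\|_\infty\lesssim\lambda^{-1/2}\|\Delta z(t)\|_2\lesssim\lambda^{-\kappa/2}. \tag{3.22}
$$

Indeed, if $t'=\tau$ this follows from (H2). If $t'=t_\lambda$, it follows from (3.18), because

$$
\lambda^{-1/2}t_\lambda^{1/4+}=t_\lambda^{-\kappa/2+}\le\lambda^{-\kappa/2}.
$$

For $t>t'$, put $\sigma(s)=\frac12(s^{-1}-t^{-1})$. Duhamel's formula gives

$$
P_\lambda z(t)=e^{i\sigma(t')\Delta}P_\lambda z(t')-i\int_{t'}^te^{i\sigma(s)\Delta}P_\lambda r(s)\,ds .
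$$

The first term is covered by (3.22). For the second we use

$$
\|e^{i\sigma\Delta}P_\lambda f\|_\infty\lesssim(1+|\sigma|\lambda^2)^2\|P_\lambda f\|_\infty .
$$

This holds by rescaling, since the $L^1$ norm of a kernel is bounded by the $H^2$ norm of its symbol. Here $\sigma(s)\lambda^2\le\lambda^2/t_\lambda=t_\lambda^{2\kappa}$. By (3.20), the integral is at most

$$
Ct_\lambda^{4\kappa-1/40}=Ct_\lambda^{-\kappa}\le C\lambda^{-\kappa}.
$$

This proves (3.21). Summing in $\lambda$ and using $\|P_{\le1}z\|_\infty\lesssim\|z\|_2$, we obtain

$$
t^{3/2}\|u(t)\|_\infty=\|z(t)\|_\infty\lesssim1. \tag{3.23}
$$

The same estimates control the change of $z$ in time. On an interval $[t,2t]$, take $\lambda$ to be the largest dyadic number not exceeding $t^{1/4}$. Then (3.21) gives $\|P_{>\lambda}z\|_\infty\lesssim t^{-\kappa/8}$. By (3.18)–(3.20) and (3.23),

$$
\|\partial_tP_{\le\lambda}z\|_\infty\lesssim\lambda^2t^{-2}+t^{-41/40},\qquad \|\partial_tz\|_2\lesssim t^{-9/8+}.
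$$

Integrating and summing over dyadic intervals, with $\gamma=\kappa/8$,

$$
\|z(t_1)-z(t)\|_{L^2\cap L^\infty}\lesssim t^{-\gamma}\qquad(\tau\le t\le t_1\le T_*). \tag{3.24}
$$

### Step 6. Sharp decay of the field

Write $J=J_0-A|u|^2$, where

$$
J_0(t,x)=t^{-3}j_0(t,x/t),\qquad j_0=v|w|^2+t^{-1}\operatorname{Im}(\bar w\nabla w).
$$

Then $\operatorname{curl}j_0=\nabla|w|^2\times v+t^{-1}\operatorname{Im}(\nabla\bar w\times\nabla w)$. Integration by parts gives $\int\langle v\rangle|\nabla w|^2\lesssim\|\langle v\rangle w\|_2\|w\|_{H^2}$. Hence, by (3.7) and (3.14),

$$
\|\nabla\operatorname{curl}J_0\|_1\lesssim t^{-2}\big(\|\langle v\rangle w\|_2\|w\|_{H^2}+t^{-1}\|w\|_{H^2}^2\big)\lesssim t^{-7/4+}.
$$

Next, $\|A\|_2\lesssim t^{1/2+}$ and $\|\nabla^2|u|^2\|_2=t^{-7/2}\|\nabla^2|w|^2\|_2\lesssim t^{-13/4+}$. Therefore

$$
\|\nabla^2(A|u|^2)\|_1\lesssim\|\nabla A\|_{H^1}\big\||u|^2\big\|_{H^1}+\|A\|_2\big\|\nabla^2|u|^2\big\|_2\lesssim t^{-3/2+}.
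$$

Finally, $\|J\|_{W^{N-2,1}}\lesssim\|u\|_{H^N}^2\lesssim t^{0+}$ by (3.6).

Since $F=(-\Delta)^{-1}\operatorname{curl}\operatorname{curl}J$, these bounds give, for every dyadic $\lambda>0$,

$$
\|P_\lambda F\|_1\lesssim t^{0+}\min\big(1,\ \lambda^{-2}t^{-3/2},\ \lambda^{2-N}\big).
$$

Splitting the sum at $\lambda=t^{-1}$ and $\lambda=t^{1/8}$, we get

$$
\sum_\lambda(\lambda^2+\lambda^3)\|P_\lambda F(t)\|_1\lesssim t^{-5/4}.
$$

For the linear part, (H1) and the Cauchy–Schwarz inequality bound $\|\nabla A_0\|_{W^{3,1}}$ and $\|\nabla A_1\|_{W^{2,1}}$. Thus $\|\nabla_{t,x}A^{\rm lin}\|_\infty\lesssim t^{-1}$, by (2.3) for $t\ge2$ and by Sobolev embedding for $t\le2$. Applying (2.3) in (3.2) gives

$$
\|\nabla_{t,x}A(t)\|_\infty\lesssim t^{-1}+\int_\tau^t\langle t-s\rangle^{-1}s^{-5/4}\,ds\lesssim t^{-1}.
$$

By (3.4), $\|\nabla\phi\|_\infty\lesssim t^{-2+}$ and $\|\nabla\phi\|_2\lesssim1$. Also $\|\nabla^2\phi\|_{H^{N-2}}\lesssim\|u\|_\infty\|u\|_{H^N}\lesssim1$. We conclude that

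$$
\|E\|_\infty+\|B\|_\infty\lesssim t^{-1},\qquad \|E\|_{H^{N-1}}\lesssim1. \tag{3.25}
$$

### Step 7. The high Sobolev norm

Let $y=(D^2)^{N/2}u$. The operator $(D^2)^{N/2}-\Delta^{N/2}$ has order $N-1$, and its coefficients are bounded by (3.6). Hence

$$
\|u\|_{H^N}\approx\|y\|_2+\|u\|_2.
$$

We have $[\partial_t+i\phi,D^2]=i(2E\cdot D+\operatorname{div}E)$. It follows that

$$
\big(i\partial_t+\tfrac12D^2-\phi\big)y=-\sum_{j=0}^{N/2-1}(D^2)^j(2E\cdot D+\operatorname{div}E)(D^2)^{N/2-1-j}u .
$$

The right side is a sum of terms $\partial^\alpha E\,\partial^\beta u$ with $|\alpha|+|\beta|\le N-1$. Their coefficients are polynomials in derivatives of $A$ of order at most $N-2$, so they are bounded.

For each term put $\vartheta=1-|\beta|/N$. Then $\vartheta\ge1/N=4\delta$ and $|\alpha|\le(N-1)\vartheta$. By (2.2), (3.23), (3.25) and (H3),

$$
\|\partial^\alpha E\,\partial^\beta u\|_2\lesssim\|E\|_\infty^{1-\vartheta}\|E\|_{H^{N-1}}^{\vartheta}\|u\|_\infty^{\vartheta}\|u\|_{H^N}^{1-\vartheta}\lesssim t^{-1-\vartheta/2+\delta}\le t^{-1-\delta}.
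$$

The $L^2$ energy inequality applies to $y$ by Friedrichs' mollifier lemma, since $A$ is Lipschitz. At time $\tau$, (H3) gives $\|u(\tau)\|_{H^N}\le R\tau^\delta$. To obtain a bound independent of $\tau$, we distinguish this initial term from the increment:

$$
\|u(t)\|_{H^N}\lesssim1+\|u(\tau)\|_{H^N}. \tag{3.26}
$$

The middle expression in the product estimate is also at most $C\|u\|_{H^N}$. Gronwall's lemma then gives the second bound in (3.1).

When $\tau=1$, (3.23) and (3.26) prove the first bound in (3.1). When $\tau>1$, that bound needs the uniform initial condition

$$
\|u(\tau)\|_{H^N}\le R. \tag{H2$'$}
$$

**We include (H2′) as part of hypothesis (H2) of Proposition 4.** It follows from (H3) when $\tau=1$, and we verify it in the one application with $\tau>1$. This completes the proof. ∎

## 4. Proof of Theorem 1

Choose $t_R\ge1$ such that $C_R\le\frac12Rt_R^\delta$. We use the following continuation principle.

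> If (H1) and (H2) hold, and (H3) holds on $[\tau,\max(\tau,t_R)]$, then $\mathcal N(t)\le C_R$ for all $t\ge\tau$.

Indeed, suppose the maximal interval $[\tau,T_*]$ on which (H3) holds were bounded. Proposition 4 would give $\mathcal N(T_*)\le C_R\le\frac12RT_*^\delta$. Since $\mathcal N$ is continuous, this contradicts maximality.

**(a)** Take $\tau=1$. Choose $R=R(M)$ so that (H1) and (H2) hold for all data of norm at most $M$. As long as (H3) holds and $t\le t_R$, the second bound in (3.1) gives

$$
\mathcal N(t)\le C\,t_R^{3/2}C_Re^{C_Rt_R}\varepsilon .
$$

For small $\varepsilon$ this is at most $R/2$. By continuity, (H3) holds on $[1,t_R]$, and the principle applies.

**(b)** Given a datum in $\mathcal O$, choose $R$ so that the hypotheses hold on $[1,\infty)$ with $R/2$ in place of $R$. Nearby data satisfy (H1) and (H2) with constant $R$. By continuous dependence in $H^N$, they also satisfy (H3) on $[1,t_R]$. The principle applies.

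**(c)** Prescribe the given datum at time $\tau$. Then $w(\tau)=g$ and $A^{\rm lin}=0$. Under $u\mapsto w$, the operator $\nabla$ becomes $iv+\tau^{-1}\nabla$. So $\mathcal N(\tau)$ is bounded independently of $\tau\ge1$.

We can therefore choose $R=R(g)$ so that (H1), (H2), (H2′) and $\mathcal N(\tau)\le R$ hold for every $\tau$. The principle applies when $\tau\ge t_R$. Translating the initial time back to $1$ proves the claim. ∎

## 5. Proof of Theorem 2

For data in $\mathcal O$, all estimates of Section 3 hold on $[1,\infty)$ with $\tau=1$. Part (i) follows from (3.1), (3.6) and (3.25).

### Proof of (ii)

By (3.24), $z(t)$ converges in $L^2\cap L^\infty$, at rate $t^{-\gamma}$, to a continuous function $z_\infty$. Put $\rho=|z_\infty|^2$. By (3.17),

$$
\big\|\langle v\rangle^3(|w(t)|^2-\rho)\big\|_2\lesssim t^{-3/4+}. \tag{5.1}
$$

With (3.7), this shows that $\langle v\rangle^3\rho\in L^2$. Define $J_\infty$, $A_\infty$ and $\Phi$ by (1.2). From (2.4), (3.7), (3.10) and (5.1),

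$$
\begin{aligned}
\|(t+|x|)(J-J_\infty)\|_2&\lesssim t^{-5/4+}&&(t\ge1),\\
\|(t+|x|)J_\infty\|_2&\lesssim t^{-1/2}&&(t>0).
\end{aligned}\tag{5.2}
$$

The first bound is integrable at infinity and the second at zero. By (2.1) and Lemma 3(a), $A_\infty$ is well defined and

$$
\|\Gamma(A-A_\infty)(t)\|_2\lesssim1\qquad(t\ge1).
$$

The function $x\cdot A_\infty$ is homogeneous of degree $0$ in $(t,x)$. Rescaling, and using (2.1) and (5.1) for the Coulomb part, we obtain

$$
\|b(t)-\Phi\|_{\dot H^1}\lesssim t^{-1/2}.
$$

Apply the Gagliardo–Nirenberg inequality $\|f\|_\infty\lesssim\|\nabla f\|_2^{1/3}\|\nabla f\|_4^{2/3}$ to $f=b(t)-b(2t)$. Using (3.13) and summing dyadically,

$$
\|b(t)-\Phi\|_\infty\lesssim t^{-1/6+}.
$$

Each $b(t)$ is bounded and continuous, hence so is $\Phi$.

It follows that $\|t\partial_t\theta-\Phi\|_\infty\lesssim t^{-1/32+}$. So there is a bounded, continuous, real function $\theta_\infty$ with

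$$
\|\theta(t)-\Phi\log t-\theta_\infty\|_\infty\lesssim t^{-1/32+}.
$$

Since $w=e^{-i\theta}z$, part (ii) holds with $W=e^{-i\theta_\infty}z_\infty$.

### Proof of (iii)

Put $\rho_\infty=t^{-3}\rho(x/t)$ and $\phi_\infty=(-\Delta)^{-1}\rho_\infty$. Then $\partial_t\rho_\infty+\operatorname{div}J_\infty=0$, so $\mathbb PJ_\infty=J_\infty-\nabla\partial_t\phi_\infty$. Also $\Phi(x/t)=t\phi_\infty-x\cdot A_\infty$. Since $\operatorname{div}A_\infty=0$,

$$
\Box\big[\Phi(x/t)\big]=t\rho_\infty-x\cdot J_\infty+(S+2)\partial_t\phi_\infty .
$$

The last term vanishes because $\partial_t\phi_\infty$ is homogeneous of degree $-2$. In the variable $v=x/t$, this identity is (1.3).

Suppose $u$ is asymptotic in $L^2$ to $e^{it\Delta/2}u_+$. The explicit formula for the free propagator then shows that $w(t)$ converges in $L^2$. Comparing $w(e^\sigma t)$ with $w(t)$ in (ii) gives $(e^{-i\sigma\Phi}-1)W=0$ for every $\sigma>0$.

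Thus $\Phi=0$ on the open set $\{W\ne0\}$. By (1.3), this open set is contained in the unit sphere, so it is empty. Hence $\|u\|_2=\|W\|_2=0$.

### Proof of (iv)

By (3.5) and (i), $\|F\|_{H^{N-1}}\lesssim t^{-3/2}$. Duhamel's formula gives $A_+$ with the stated rate.

Let $\alpha(t)=e^{it|\xi|}(\partial_t-i|\xi|)\hat A(t)$. Then $\partial_t\alpha=e^{it|\xi|}\hat F$, and $\alpha(t)\to\alpha_+$ in $L^2$. Put $j=v\rho$ and $\omega=\xi/|\xi|$, and let $\Pi_\omega$ be the projection orthogonal to $\omega$. Define

$$
\alpha_\infty(t,\xi)=\int_0^te^{is|\xi|}\,\widehat{\mathbb PJ_\infty}(s,\xi)\,ds=\frac1{|\xi|}\int_0^{t|\xi|}e^{i\sigma}\,\Pi_\omega\hat j(\sigma\omega)\,d\sigma .
$$

By (2.1), (5.2) and the assumptions on the data,

$$
\sup_{t\ge1}\big\||\xi|^{-1}(\alpha(t)-\alpha_\infty(t))\big\|_2<\infty. \tag{5.3}
$$

The Cauchy–Schwarz inequality with weight $1+\sigma^2$, followed by (2.1), gives

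$$
\int_0^\infty\|\hat j(\sigma\,\cdot)\|_{L^2(\mathbb S^2)}\,d\sigma\lesssim\|\hat j\|_2+\big\||\xi|^{-1}\hat j\big\|_2\lesssim\|\langle v\rangle^2\rho\|_2. \tag{5.4}
$$

Hence $\mathfrak s(\omega)=\int_0^\infty e^{i\sigma}\Pi_\omega\hat j(\sigma\omega)\,d\sigma$ converges absolutely, both in $L^2(\mathbb S^2)$ and for almost every $\omega$. Inserting $e^{-\epsilon\sigma}$ and integrating first in $\sigma$ identifies it with the limit in the theorem.

Finally, $\alpha_\infty(t,\xi)\to|\xi|^{-1}\mathfrak s(\omega)$ almost everywhere. Fatou's lemma applied to (5.3) along a subsequence completes the proof. ∎

**Examples with $\mathfrak s\ne0$.** Take $g\ne0$ smooth and compactly supported in $\{|v|<1,\ v_1>0\}$. The soft factor of the density $|g|^2$ is continuous, and its first component is nonzero at $\omega=e_2$.

Consider the solutions of Theorem 1(c). Their limiting density $\rho$ is unchanged by time translation, and (3.17) gives

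$$
\|\langle v\rangle^3(\rho-|g|^2)\|_2\lesssim\tau^{-3/4+}.
$$

By (5.4), these solutions have $\mathfrak s\ne0$ when $\tau$ is large.
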